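\documentclass[onecolumn]{IEEEtran}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}[1]{\mathbf{#1}}

\title{Asymptotically tight bounds for sparse rulers and difference bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A difference basis for $N$ is a set of integers whose differences include $1,\dots,N$. It is a sparse ruler if it lies in $[0,N]$. In both cases the minimum size is asymptotic to a constant times $\sqrt N$, and the problem of finding the two constants goes back to the 1940s. In this paper, we prove that each constant equals the optimum of the corresponding continuous relaxation, and that both lie between $1.5602$ and $1.5618$. The earlier upper bounds were $\sqrt3=1.732\ldots$ for sparse rulers, due to Wichmann in 1963, and about $1.625$ for difference bases. In particular, the conjecture that Wichmann's rulers are asymptotically optimal is false. We also show that requiring $\lambda$ representations of every difference multiplies the size of a difference basis by $\sqrt\lambda+o(1)$, for every fixed $\lambda$. The proof expands a fixed finite pattern over a large alphabet, using matchings between its points and a Reed--Solomon code over the cyclotomic integers.
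\end{abstract}

\section{Introduction}

Sparse rulers measure every integer distance up to their length with few marks. They appear in antenna design as minimum-redundancy linear arrays \cite{Moffet68}, and in graph theory as the label sets of graceful graphs. A set $A\subseteq\Z$ is a \emph{$\lambda$-fold difference basis for $N$} if each of $1,\dots,N$ can be written in at least $\lambda$ ways as $a-a'$ with $a,a'\in A$. Let $D_\lambda(N)$ be the minimum size of such a set. A \emph{sparse ruler of length $N$} is a $1$-fold difference basis for $N$ contained in $[0,N]$. Let $R(N)$ be its minimum size.

R\'edei and R\'enyi \cite{RR49} proved that $D_1(N)^2/N$ converges, and Erd\H{o}s and G\'al \cite{EG48} treated $R(N)^2/N$ (see also \cite{Leech56}). Finding the latter limit is Problem 170 in the collection of Erd\H{o}s problems \cite{Bloom}. Leech \cite{Leech56} showed that both limits are at least $2.434\ldots$, and Bernshteyn and Tait \cite{BT19} showed that this inequality is strict. For difference bases, Golay's upper bound $2.6571\ldots$ \cite{Golay72} was recently lowered to about $2.639$ by a computer search \cite{GGTW25}. For sparse rulers, Wichmann \cite{Wichmann63} obtained the upper bound $3$. On the evidence of computations, his rulers have been conjectured to be asymptotically optimal (see \cite{Pegg20,Bloom}).

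Replacing the set $A$ by a nonnegative function gives an autocorrelation problem studied by Barnard and Steinerberger \cite{BS20}. Kravitz \cite{Kravitz21} proved that this relaxation describes $D_\lambda(N)$ in the limit $\lambda\to\infty$. A large $\lambda$ is what allows the numbers of representations in a random set to concentrate. For $\lambda=1$, a random set of size $O(\sqrt N)$ misses a constant proportion of the differences.

We show that the relaxation is nevertheless tight for every $\lambda$, and also for rulers. The paper has two main results.
\begin{itemize}
\item {\bf First Upper Bound:} Every solution of the continuous problem can be turned into difference bases with no asymptotic loss, and into sparse rulers if it is supported on $[0,1]$. Hence
\[
R(N)=(\rho+o(1))\sqrt N,\qquad D_\lambda(N)=(\tau+o(1))\sqrt{\lambda N}
\]
for every fixed $\lambda$, where $\rho$ and $\tau$ are the continuous optima defined in \eqref{eq:constants}.
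\item {\bf Second Upper Bound:} An explicit solution of the continuous problem gives $\rho^2<2.439$. Together with Leech's bound, this yields
\[
1.5602<\tau\le\rho<1.5618 .
\]
\end{itemize}

The strategy has a parallel in the work of Kong, Tamo and Wei \cite{KTW24} on codes for insertions and deletions. They bound the size of a code by a fractional relaxation, and use hypergraph matchings to show that the bound is attained asymptotically when the length is fixed and the alphabet grows. In a second argument they pass to a Reed--Solomon code, in which each error pattern is realized by only one codeword. We likewise fix a finite pattern, let the alphabet grow, and use linear algebra so that each part of the pattern realizes each of its targets once. The matching theorem used in \cite{KTW24} does not apply directly here, because differences come from pairs of marks, and pairs cannot be selected independently. Its replacement is Lemma \ref{lem:pencil}, the main new step. It assigns a hyperplane of differences to every edge in a family of edge-disjoint matchings, in such a way that the hyperplanes of each matching cover the space with little overlap.

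Section \ref{sec:main} fixes notation, states the results and compares them with earlier bounds. Section \ref{sec:upper} proves the two upper bounds, and Section \ref{sec:lower} proves the matching lower bounds. One polynomial inequality is verified in the appendix.

\section{Preliminaries and main results}\label{sec:main}

\subsection{Notations and preliminary results}

We write $[n]\triangleq\{1,\dots,n\}$ and $x_+\triangleq\max\{x,0\}$. For subsets $A,B$ of an abelian group, $A-B\triangleq\{a-b:a\in A,\ b\in B\}$. For a finite set $A\subseteq\Z$, let
\[
r_A(t)\triangleq|\{(a,a')\in A^2:a-a'=t\}|.
\]
Note that $r_A(-t)=r_A(t)\le r_A(0)=|A|$.

Let $\mu$ be a finite nonnegative Borel measure on $\mathbb R$, of total mass $\|\mu\|$. Its \emph{difference measure} is the image of $\mu\times\mu$ under $(x,y)\mapsto x-y$. We call $\mu$ \emph{admissible} if its difference measure is at least the Lebesgue measure on every Borel subset of $[-1,1]$. Define
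\begin{equation}\label{eq:constants}
\tau\triangleq\inf\{\|\mu\|:\mu\text{ admissible}\},\qquad
\rho\triangleq\inf\{\|\mu\|:\mu\text{ admissible and supported on }[0,1]\}.
\end{equation}
Clearly $\tau\le\rho$. Convolving with a narrow bump and rescaling shows that $\tau$ is unchanged if $\mu$ is required to have a density. Thus $\tau$ is the constant of \cite{Kravitz21}.

We need two standard constructions. The first will cover a small exceptional set of differences.

\begin{lemma}\label{lem:simple}
For every integer $k\ge1$ there is a sparse ruler $T_k$ of length $k$ with $|T_k|\le2\sqrt k+2$.
\end{lemma}
\begin{IEEEproof}
Put $c=\lceil\sqrt k\rceil$. Take $0,1,\dots,c-1$ together with the nonnegative terms of $k,k-c,k-2c,\dots$. For each $t\in[k]$, one of these terms lies in $[t,t+c-1]$.
\end{IEEEproof}

The second is a quotient of Ruzsa's Sidon set \cite{Ruzsa93}.

\begin{lemma}\label{lem:sidon}
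Let $\ell\equiv1\pmod\lambda$ be a prime, and put $m=\ell-1$, $\ell'=m/\lambda$ and $v=\ell\ell'$. There are distinct integers $s_1,\dots,s_m\in[0,v-1]$ with the following property. If $t$ is divisible by neither $\ell$ nor $\ell'$, then $t\equiv s_i-s_j\pmod v$ for $\lambda$ ordered pairs $(i,j)$ with $i\ne j$.
\end{lemma}
\begin{IEEEproof}
Let $\omega$ generate $\F_\ell^*$, and let $G$ be the subgroup of order $\lambda$. The map $t\mapsto(t\bmod\ell,\omega^tG)$ is an isomorphism from $\Z/v\Z$ to $\F_\ell\times(\F_\ell^*/G)$. Let $s_i$ correspond to $(i,iG)$. The given $t$ corresponds to $(\alpha,\beta G)$ with $\alpha\ne0$ and $1\notin\beta G$. Each $c\in\beta G$ gives a different solution, namely $j=\alpha/(c-1)$ and $i=cj$.
\end{IEEEproof}

\subsection{Upper bounds on $R(N)$ and $D_\lambda(N)$}

The best earlier upper bounds known to us are the following. Neither of the next two theorems is used in our proofs.

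\begin{theorem}[\cite{Wichmann63,GGTW25}]\label{thm:old}
As $N\to\infty$, we have $R(N)^2\le(3+o(1))N$ and $D_1(N)^2\le(c_0+o(1))N$, where $c_0\approx2.639$.
\end{theorem}

\begin{theorem}[\cite{Kravitz21}]\label{thm:kravitz}
It holds that
\[
\lim_{\lambda\to\infty}\liminf_{N\to\infty}\frac{D_\lambda(N)}{\sqrt{\lambda N}}
=\lim_{\lambda\to\infty}\limsup_{N\to\infty}\frac{D_\lambda(N)}{\sqrt{\lambda N}}=\tau .
\]
\end{theorem}

Our first result removes the limit in $\lambda$ and also applies to rulers.

\begin{theorem}\label{thm:transfer}
Let $\lambda$ be a fixed positive integer. As $N\to\infty$,
\[
D_\lambda(N)\le(\tau+o(1))\sqrt{\lambda N}\qquad\text{and}\qquad R(N)\le(\rho+o(1))\sqrt N .
\]
\end{theorem}

Our second result bounds the constants.

\begin{theorem}\label{thm:measure}
It holds that $\rho^2\le\frac{190969}{78300}<2.439$.
\end{theorem}

\subsection{Lower bounds on $R(N)$ and $D_\lambda(N)$}

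The lower bounds are essentially known. The first two statements below are the easy direction of the relaxation, as in \cite{Kravitz21}. The third is the Fourier bound of \cite{RR49,Leech56}, in the continuous form of \cite{BS20}.

\begin{proposition}\label{prop:lower}
We have $D_\lambda(N)\ge\tau\sqrt{\lambda N}$ and $R(N)\ge(\rho-o(1))\sqrt N$. Moreover,
\[
\tau^2\ge\max_{\xi>0}\Big(2-\frac{2\sin\xi}{\xi}\Big)>2.4344 .
\]
\end{proposition}

Combining this with Theorems \ref{thm:transfer} and \ref{thm:measure} gives the asymptotics of both functions.

\begin{corollary}\label{cor:main}
For every fixed positive integer $\lambda$,
\[
\lim_{N\to\infty}\frac{R(N)}{\sqrt N}=\rho,\qquad
\lim_{N\to\infty}\frac{D_\lambda(N)}{\sqrt{\lambda N}}=\tau,\qquad
1.5602<\tau\le\rho<1.5618 .
\]
\end{corollary}

\subsubsection*{The case of sparse rulers}
The range for $\lim R(N)^2/N$ shrinks from $[2.434,3]$ to $[2.434,2.439]$. Equivalently, the longest sparse ruler with $k$ marks has length $(\rho^{-2}+o(1))k^2$, where $0.410<\rho^{-2}<0.411$. Wichmann's rulers have length $(1/3+o(1))k^2$, so they are not optimal for any sufficiently large $k$.

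\subsubsection*{The case of difference bases}
The upper bound on $\lim D_1(N)^2/N$ drops from about $2.639$ to $2.439$. Schmutz and Tait \cite{ST25} proved that $D_\lambda(N)/\sqrt{\lambda N}$ converges for each $\lambda$, and Corollary \ref{cor:main} shows that the limit does not depend on $\lambda$. It also places the autocorrelation constant $\tau^{-2}$ between $0.410$ and $0.411$, whereas the example in \cite{BS20} gives about $0.37$.

\begin{remark}
We do not obtain a closed form for $\rho$ or $\tau$, and we do not decide whether they are equal. Our rulers are shown to overtake Wichmann's only at lengths far beyond the reach of computer searches.
\end{remark}

\section{Upper bounds on the size of difference bases}\label{sec:upper}

\subsection{Proof of Theorem \ref{thm:transfer}}

The construction has three steps. The first turns a measure into a finite pattern in which every difference has many representations. It follows the sampling argument of Cilleruelo, Ruzsa and Vinuesa \cite{CRV10} and of Kravitz \cite{Kravitz21}.

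\begin{lemma}\label{lem:sample}
Let $\mu$ be admissible and $0<\eps<1$. For every sufficiently large integer $M$ and every real $K\in[M^{1/4},M^{1/2}]$, there is a set $H\subseteq\Z$ such that
\[
|H|\le(1+\eps)\|\mu\|\sqrt{KM}\qquad\text{and}\qquad r_H(g)\ge K\ \text{ for all integers } |g|\le(1-\eps)M .
\]
If $\mu$ is supported on $[0,1]$, then we may take $H\subseteq[0,(1+\eps)M]$.
\end{lemma}

The second step trades a multiplicity of $p$ for one extra coordinate in $\F_p$.

\begin{lemma}\label{lem:pencil}
Let $m\ge2$ and $M_0\ge1$ be integers, and let $p\ge2m$ be a prime. Let $H_1,H_2\subseteq\Z$ be finite sets with $r_{H_1}(g)\ge p$ and $r_{H_2}(g)\ge m$ for all integers $|g|\le M_0$. Then there are an integer $d\ge1$ and sets
\[
B_1,\dots,B_m\subseteq(H_1\cup H_2)\times\F_p^{2d+1},\qquad |B_i|\le(|H_1|+|H_2|)\,p^d,
\]
such that $B_i-B_j\supseteq\{-M_0,\dots,M_0\}\times\F_p^{2d+1}$ whenever $i\ne j$.
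\end{lemma}

The third step writes the coordinates in $\F_p$ as digits of an integer. After each of them we insert a large digit that absorbs its carry. These digits are drawn from the following sets.

\begin{lemma}\label{lem:carry}
For every $m\ge2$ there are positive integers $b$ and $C$ with the following property. For every integer $L\ge2$, with $n=L^{2b}$, there are sets of integers $P_1,\dots,P_m\subseteq[-Cn,Cn]$, each of size at most $(L+C)^b$, such that for $i\ne j$ every residue class modulo $n$ contains an integer $z$ with
\[
\{z,z+1\}\subseteq P_i-P_j .
\]
\end{lemma}

We deduce the theorem first and prove the three lemmas afterwards.

\begin{IEEEproof}[Proof of Theorem \ref{thm:transfer}]
Fix $0<\eps<1/10$ and an admissible measure $\mu$. For the bound on $R(N)$, take $\lambda=1$ and $\mu$ supported on $[0,1]$. We call this the ruler case.

\emph{Parameters.} Choose a prime $\ell\equiv1\pmod\lambda$ with $\ell'=(\ell-1)/\lambda\ge1/\eps$. Take $m,v,s_1,\dots,s_m$ from Lemma \ref{lem:sidon}, and note that $m^2\le\lambda v$. Take $b$ and $C$ from Lemma \ref{lem:carry}. Next choose a prime $p\ge4m^2$ and put $M=p^2$, where $p$ is so large that $p^{-1/4}\le\eps$, $9C\le\eps M$, and Lemma \ref{lem:sample} applies. That lemma, with $K=p$ and with $K=\sqrt p\ge m$, gives sets $H_1$ and $H_2$ satisfying
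\begin{equation}\label{eq:H}
|H_1|+|H_2|\le(1+\eps)^2\|\mu\|\sqrt{pM}.
\end{equation}
Apply Lemma \ref{lem:pencil} with $M_0=\lfloor(1-\eps)M\rfloor$ to obtain $d$ and $B_1,\dots,B_m$, and put $\kappa=2d+1$. All these objects are now fixed.

For an integer $L\ge2$, put
\[
n=L^{2b},\qquad Q=(pn)^\kappa,\qquad N_L=vQM .
\]
Given a large $N$, let $L$ be the largest integer with $(1+2\eps)N_L\le N$. Then $L\to\infty$ with $N$. Since $N_{L+1}/N_L\to1$ and $(1-2\eps)/(1+2\eps)>1-4\eps$, for large $N$ we have
\begin{equation}\label{eq:NL}
(1-2\eps)N_L\ge(1-4\eps)N .
\end{equation}

\emph{Construction.} Identify $\F_p$ with $\{0,\dots,p-1\}$. Let $A=A_1\cup\dots\cup A_m$, where $A_i$ consists of the integers
\[
s_i+v\Big(Qh+\sum_{k=0}^{\kappa-1}(pn)^k(y_k+px_k)\Big),\qquad
(h,y_0,\dots,y_{\kappa-1})\in B_i,\quad x_0,\dots,x_{\kappa-1}\in P_i .
\]
We have $p^dL^{b\kappa}=\sqrt{Q/p}$. Hence \eqref{eq:H} gives
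\begin{equation}\label{eq:size}
|A|\le m(|H_1|+|H_2|)\sqrt{Q/p}\,\Big(1+\frac CL\Big)^{b\kappa}
\le\big((1+\eps)^2\|\mu\|+o(1)\big)\sqrt{\lambda N}.
\end{equation}
Since $|y_k+px_k|\le2Cpn$, the sum over $k$ has absolute value at most $4CQ$. In the ruler case, $A$ therefore has diameter at most $vQ((1+\eps)M+8C+1)\le(1+2\eps)N_L\le N$.

\emph{Differences.} Let $1\le t\le(1-2\eps)N_L$ be divisible by neither $\ell$ nor $\ell'$. Let $(i,j)$ be any of the $\lambda$ pairs given by Lemma \ref{lem:sidon}. We claim that $t\in A_i-A_j$.

Put $t_0=(t-s_i+s_j)/v$. For $k=0,\dots,\kappa-1$, let $w_k\in\{0,\dots,p-1\}$ be the residue of $t_k$ modulo $p$. By Lemma \ref{lem:carry}, choose $z_k\equiv(t_k-w_k)/p\pmod n$ with $\{z_k,z_k+1\}\subseteq P_i-P_j$. Then define the integer $t_{k+1}$ by $t_k=w_k+pz_k+pn\,t_{k+1}$. With $g=t_\kappa$, we obtain
\begin{equation}\label{eq:digits}
t_0=Qg+\sum_{k=0}^{\kappa-1}(pn)^k(w_k+pz_k).
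\end{equation}
As $|z_k|\le2Cn$, the sum in \eqref{eq:digits} has absolute value at most $6CQ$. Thus $|g|\le(1-2\eps)M+7C$, and so $|g|\le M_0$.

By Lemma \ref{lem:pencil}, there are $(h,\vv y)\in B_i$ and $(h',\vv y')\in B_j$ with $h-h'=g$ and $y_k-y_k'\equiv w_k\pmod p$ for all $k$. As integers, $y_k-y'_k=w_k-p\delta_k$ with $\delta_k\in\{0,1\}$. Choose $x_k\in P_i$ and $x_k'\in P_j$ with $x_k-x'_k=z_k+\delta_k$. Then
\[
(y_k+px_k)-(y'_k+px'_k)=w_k+pz_k .
\]
By \eqref{eq:digits}, the corresponding elements of $A_i$ and $A_j$ differ by $t$. This proves the claim. The sets $A_i$ lie in distinct residue classes modulo $v$, so $r_A(t)\ge\lambda$.

\emph{Exceptional differences.} Put $k_0=\lceil4\eps N\rceil$. By \eqref{eq:NL}, every remaining $t\in[N]$ is a multiple of $\ell$, is a multiple of $\ell'$, or lies in $[N-k_0,N]$. By Lemma \ref{lem:simple}, it is a difference of two elements of
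\[
T=\ell\,T_{\lfloor N/\ell\rfloor}\ \cup\ \ell'\,T_{\lfloor N/\ell'\rfloor}\ \cup\ T_{k_0}\ \cup\ (N-k_0+T_{k_0})\subseteq[0,N],
\]
where $\ell\,T_k$ denotes the dilate of $T_k$ by $\ell$. Moreover, $|T|\le12\sqrt{\eps N}+12$.

The union of $A$ with $\lambda$ disjoint translates of $T$ is thus a $\lambda$-fold difference basis for $N$. In the ruler case, we translate $A$ into $[0,N]$ and add $T$ itself, which gives a sparse ruler. By \eqref{eq:size}, the resulting set has size at most
\[
\big((1+\eps)^2\|\mu\|+12\sqrt{\lambda\eps}+o(1)\big)\sqrt{\lambda N}.
\]
Letting $\eps\to0$ and taking the infimum over $\mu$ proves both bounds.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:sample}]
Put $\eta=\eps/3$ and $W=\lceil\eta M\rceil$. For $i,k\in\Z$, let $\mu_i=\mu([i/M,(i+1)/M))$ and $\nu_k=\sum_i\mu_{i+k}\mu_i$. If $k_1\le M(x-y)\le k_2$ with $k_1,k_2\in\Z$, then $k_1\le\lfloor Mx\rfloor-\lfloor My\rfloor\le k_2$. Admissibility therefore gives
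\[
\sum_{k=k_1}^{k_2}\nu_k\ge\frac{k_2-k_1}{M}\qquad(-M\le k_1\le k_2\le M).
\]
Let $w_i=\frac1W\sum_{j=0}^{W-1}\mu_{i-j}$. Then $\sum_iw_i=\|\mu\|$ and $w_i\le\|\mu\|/(\eta M)$. For $|g|\le M-W$, we have
\begin{equation}\label{eq:smooth}
\sum_iw_{i+g}w_i=\frac1{W^2}\sum_{j=0}^{W-1}\ \sum_{k=g-j}^{g-j+W-1}\nu_k\ge\frac{W-1}{WM}.
\end{equation}

Include each $i\in\Z$ in $H$ independently with probability $(1+\eta)\sqrt{KM}\,w_i$, which is at most $1$ for large $M$. By Markov's inequality, with probability at least $\eta/(1+\eta)$ we have
\[
|H|\le(1+\eta)^2\|\mu\|\sqrt{KM}\le(1+\eps)\|\mu\|\sqrt{KM}.
\]

Fix $1\le g\le M-W$ and let $E=\E\,r_H(g)$. By \eqref{eq:smooth}, $E\ge(1+2\eta)K$ for large $M$, and hence $K\le(1-\eta)E$. Split the pairs $\{i,i+g\}$ into two classes by the parity of $\lfloor i/g\rfloor$. The pairs within a class are disjoint. Thus $r_H(g)=X_0+X_1$, where each $X_j$ is a sum of independent indicators. If $r_H(g)<K$, then $X_j<\E X_j-\eta E/2$ for some $j$. By Chernoff's bound $\Pr[X_j<\E X_j-s]\le\exp(-s^2/(2\E X_j))$, this has probability at most $2\exp(-\eta^2K/8)$.

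Since $K\ge M^{1/4}$, the sum of these probabilities over $g$ tends to $0$. So some $H$ satisfies the size bound and has $r_H(g)\ge K$ for $1\le g\le M-W$, and then also for $|g|\le M-W$. For large $M$ we have $M-W\ge(1-\eps)M$. Finally, if $\mu$ is supported on $[0,1]$, then $w_i=0$ outside $[0,M+W-1]\subseteq[0,(1+\eps)M]$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:pencil}]
Let
\[
\Gamma=\{(i,j,g)\in\Z^3:1\le i<j\le m,\ |g|\le M_0\},\qquad d=|\Gamma|,
\]
and let $\Gamma_k$ be the set of triples with first entry $k$. Write the vectors of $\F_p^{2d+1}$ as $\vv w=((\vv w_\gamma)_{\gamma\in\Gamma},w_*)$, with $\vv w_\gamma\in\F_p^2$ and $w_*\in\F_p$. A \emph{line} means a one-dimensional subspace of $\F_p^2$. There are $p+1$ lines, and they cover $\F_p^2$. Fix a generator of each line.

\emph{Claim.} Let $\cL$ be a set of at most $p+1-m$ lines. Let $H\subseteq\Z$ be finite, with $r_H(g)\ge|\cL|$ for $|g|\le M_0$. Then there are sets $B_1',\dots,B_m'\subseteq H\times\F_p^{2d+1}$ of size $|H|p^d$ such that, for every $\gamma=(i,j,g)\in\Gamma$, the set $B_i'-B_j'$ contains all $(g,\vv w)$ for which $\vv w_\gamma$ lies on a line of $\cL$.

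To prove the claim, consider the vertex set $[m]\times H$. For $\gamma=(i,j,g)$, the edges $\{(i,h),(j,h')\}$ with $h-h'=g$ form a matching of size $r_H(g)$. Let $\cM_\gamma$ consist of $|\cL|$ of these edges, labeled bijectively by the lines of $\cL$. An edge determines its triple $\gamma$, so the matchings $\cM_\gamma$ are pairwise edge-disjoint.

Fix distinct lines $\Lambda_1,\dots,\Lambda_m$ outside $\cL$. For a vertex $u=(k,h)$ and $\gamma\in\Gamma$, define $\vv c_{u,\gamma}\in\F_p^2$ as follows. If $u$ lies in an edge of $\cM_\gamma$, it is the generator of the label of that edge. Otherwise it is the generator of $\Lambda_k$. Put
\[
Y_u=\Big\{\Big((x_\gamma\vv c_{u,\gamma})_{\gamma\in\Gamma},\ \sum_{\gamma\in\Gamma_k}x_\gamma\Big):\vv x\in\F_p^\Gamma\Big\},
\qquad B_k'=\bigcup_{h\in H}\{h\}\times Y_{(k,h)} .
\]
Each $Y_u$ has $p^d$ elements.

Let $\gamma=(i,j,g)$, and suppose that $\vv w_\gamma$ lies on $\Lambda\in\cL$. Let $u=(i,h)$ and $u'=(j,h')$ be the ends of the edge of $\cM_\gamma$ labeled $\Lambda$. Since $h-h'=g$, it suffices to show that $\vv w\in Y_u-Y_{u'}$.

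For every $\beta\in\Gamma\setminus\{\gamma\}$, the vectors $\vv c_{u,\beta}$ and $\vv c_{u',\beta}$ generate different lines. Indeed, if $\cM_\beta$ covers both vertices, then it covers them by different edges, because $\{u,u'\}\notin\cM_\beta$. If it covers exactly one of them, then exactly one of the two lines is in $\cL$. If it covers neither, then the lines are $\Lambda_i\ne\Lambda_j$. Hence there are unique $x_\beta,x'_\beta\in\F_p$ with
\[
x_\beta\vv c_{u,\beta}-x'_\beta\vv c_{u',\beta}=\vv w_\beta .
\]
In the coordinate $\gamma$ we have $\vv c_{u,\gamma}=\vv c_{u',\gamma}$, and $\vv w_\gamma=\sigma\vv c_{u,\gamma}$ for some $\sigma\in\F_p$. So $x_\gamma=\theta+\sigma$ and $x'_\gamma=\theta$ solve the corresponding equation for every $\theta\in\F_p$. Since $\gamma\in\Gamma_i\setminus\Gamma_j$, the last coordinate of the difference is
\[
\sum_{\beta\in\Gamma_i}x_\beta-\sum_{\beta\in\Gamma_j}x'_\beta=\theta+(\text{a quantity independent of }\theta).
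\]
One choice of $\theta$ makes it equal to $w_*$. This proves the claim.

Now split the $p+1$ lines into a set $\cL_1$ of size $p+1-m$ and a set $\cL_2$ of size $m\le p+1-m$. Apply the claim to $(\cL_1,H_1)$ and to $(\cL_2,H_2)$, and let $B_i$ be the union of the two resulting sets with index $i$. Every $\vv w_\gamma$ lies on some line, so the required inclusion holds for $i<j$. Negation gives it for $i>j$.
\end{IEEEproof}

For the last lemma we use the two parity checks of a Reed--Solomon code whose evaluation points differ by units. Such points in cyclotomic rings are classical, and Desmedt and Frankel \cite{DF94} used them for secret sharing. Expanding a finite configuration by Reed--Solomon checks is also the basis of Davydov's concatenating constructions of covering codes (see \cite{DMP25}).

\begin{IEEEproof}[Proof of Lemma \ref{lem:carry}]
Let $q>m$ be a prime and $\zeta$ a primitive $q$th root of unity. Put $b=q-1$, and identify $\Z[\zeta]$ with $\Z^b$ by a fixed basis. For $i\in[m]$, let $\alpha_i=1+\zeta+\dots+\zeta^{i-1}$. For $i<j$, the element
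\[
\alpha_j-\alpha_i=\zeta^i\,\frac{1-\zeta^{j-i}}{1-\zeta}
\]
is a unit, because $\zeta$ is a power of $\zeta^{j-i}$. Define $\psi_i:\Z^b\to\Z^{2b}$ by $\psi_i(a)=(a,\alpha_ia)$. Then, for $i\ne j$, the map
\[
U_{ij}(a,a')=\psi_i(a)-\psi_j(a')
\]
is an automorphism of $\Z^{2b}$.

Let $\vv e_1,\dots,\vv e_{2b}$ be the standard basis. Let $J$ be the nilpotent matrix with $J\vv e_k=\vv e_{k+1}$ for $k<2b$ and $J\vv e_{2b}=\vv 0$. Choose a positive integer $c$ such that, for all $i\ne j$ and all $\boldsymbol\theta\in[0,1]^{2b}$,
\[
\|U_{ij}^{-1}JU_{ij}\boldsymbol\theta\|_\infty+\|U_{ij}^{-1}\vv e_1\|_\infty\le c .
\]
This choice does not involve $L$. Define $\pi:\Z^{2b}\to\Z$ by $\pi(\vv z)=\sum_kz_kL^{k-1}$. It sends $(LI-J)\vv e_k$ to $0$ for $k<2b$, and to $n$ for $k=2b$. Hence
\begin{equation}\label{eq:lattice}
\pi\big((LI-J)\Z^{2b}\big)\subseteq n\Z .
\end{equation}
Put
\[
P_i=\pi\Big(\psi_i\big(\{-c,\dots,L+c\}^b\big)\Big).
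\]
Then $|P_i|\le(L+2c+1)^b$, and every element of $P_i$ is $O_m(L\cdot L^{2b-1})$. Both size conditions therefore hold for some $C$ depending only on $m$.

Fix $i\ne j$ and an integer $x$. Write $U=U_{ij}$ and $J'=U^{-1}JU$. The matrix $LI-J'$ is invertible over $\mathbb R$, so we can write
\[
U^{-1}(x\vv e_1)=(LI-J')(\vv k+\boldsymbol\theta),\qquad \vv k\in\Z^{2b},\quad\boldsymbol\theta\in[0,1)^{2b}.
\]
The vector $\vv y=(LI-J')\boldsymbol\theta$ is then integral, and $U\vv y=x\vv e_1-(LI-J)U\vv k$. By \eqref{eq:lattice}, the integer $z=\pi(U\vv y)$ is congruent to $x$ modulo $n$. By the choice of $c$, both $\vv y$ and $\vv y+U^{-1}\vv e_1$ lie in $\{-c,\dots,L+c\}^{2b}$. The map $\pi\circ U$ sends this box onto $P_i-P_j$, and it sends these two vectors to $z$ and $z+1$.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{thm:measure}}

Our measure consists of an atom at the left end, followed by a gap and then a nondecreasing density. Let
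\[
f(y)=\frac{13y+9y^2-16y^3+3y^4+y^5}{10},\qquad
\bar f(z)\triangleq1-f(1-z)=\frac{11z^2+6z^3-8z^4+z^5}{10}.
\]
On $[0,1]$ we have $10\bar f'(z)=z(22+18z-32z^2+5z^3)\ge0$. So both polynomials increase from $0$ to $1$ on this interval. The following inequality is proved in the appendix.

\begin{lemma}\label{lem:poly}
Let $a=\frac{29}{50}$, $F(z)=\int_0^zf(y)\,dy$ and $S(w)=\int_0^wf(y)\bar f(w-y)\,dy$. Then, for $0\le z\le1$,
\[
F(z)-a\bar f(z)\ge S\big((z-\tfrac14)_+\big).
\]
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{thm:measure}]
Define a nondecreasing function $\phi$ on $(-\infty,\frac32]$ by
\[
\phi(x)=\begin{cases}
0,&x\le\frac14,\\
f(x-\frac14),&\frac14\le x\le\frac54,\\
1,&\frac54\le x\le\frac32 .
\end{cases}
\]
Let $\mu_0$ be the measure on $[0,\frac32]$ with an atom of mass $a$ at $0$ and density $\phi$ elsewhere. Then
\[
\|\mu_0\|=a+F(1)+\frac14=\frac{29}{50}+\frac{47}{75}+\frac14=\frac{437}{300}.
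\]
The difference measure of $\mu_0$ is symmetric, and on $(0,\frac32]$ it has density
\[
\Phi(t)=a\phi(t)+\int_0^{3/2}\phi(x-t)\phi(x)\,dx .
\]

We show that $\Phi(t)\ge a$ on this interval. For $t\ge\frac54$ the first term already equals $a$. For $t=\frac54-z$ with $0\le z\le1$, substituting $x=t+\frac14+y$ gives
\begin{align*}
\Phi(t)&=a\big(1-\bar f(z)\big)+\int_0^zf(y)\Big(1-\bar f\big((z-\tfrac14-y)_+\big)\Big)dy\\
&=a+F(z)-a\bar f(z)-S\big((z-\tfrac14)_+\big),
\end{align*}
which is at least $a$ by Lemma \ref{lem:poly}. For $t\le\frac14$ the first term of $\Phi$ vanishes and the integral is nonincreasing in $t$. Thus $\Phi(t)\ge\Phi(\frac14)\ge a$.

Now push $\mu_0$ forward under $x\mapsto2x/3$ and divide it by $\sqrt{3a/2}$. The result is an admissible measure on $[0,1]$. Therefore
\[
\rho^2\le\frac{(437/300)^2}{87/100}=\frac{190969}{78300}.
\]
\end{IEEEproof}

\section{Lower bounds on the size of difference bases}\label{sec:lower}

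We give the short proof of the lower bounds so that Corollary \ref{cor:main} is self-contained.

\begin{IEEEproof}[Proof of Proposition \ref{prop:lower}]
Let $A$ be a $\lambda$-fold difference basis for $N$. Let $\mu_A$ have density $\sqrt{N/\lambda}$ on $\bigcup_{a\in A}[a/N,(a+1)/N)$, and density $0$ elsewhere. Its difference measure has density
\[
\frac1\lambda\sum_{k\in\Z}r_A(k)\,(1-|Nt-k|)_+,
\]
which is at least $1$ for $|t|\le1$. So $\mu_A$ is admissible, and $|A|/\sqrt{\lambda N}=\|\mu_A\|\ge\tau$.

If $A$ is a sparse ruler, then $\mu_A$ is supported on $[0,1+1/N]$. Take optimal rulers along a sequence of lengths on which $R(N)/\sqrt N$ tends to its limit inferior, which is finite by Lemma \ref{lem:simple}. A subsequence of the measures $\mu_A$ converges weakly to a measure $\mu$ on $[0,1]$, whose mass is this limit inferior. For every continuous function $\varphi\ge0$, the inequality
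\[
\iint\varphi(x-y)\,d\mu_A(x)\,d\mu_A(y)\ge\int_{-1}^1\varphi(t)\,dt
\]
passes to the limit. Hence $\mu$ is admissible, and $\liminf R(N)/\sqrt N\ge\rho$.

Finally, the difference measure of any admissible $\mu$ is the Lebesgue measure on $[-1,1]$ plus a nonnegative measure of mass $\|\mu\|^2-2$. Integrating $\cos(\xi t)$ against it gives
\[
0\le\Big|\int e^{\mathrm i\xi x}\,d\mu(x)\Big|^2\le\frac{2\sin\xi}{\xi}+\|\mu\|^2-2 .
\]
This is the stated bound on $\tau^2$. The choice $\xi=4.5$, for which $\sin\xi<-0.9775$, gives $\tau^2>2.4344$.
\end{IEEEproof}

\appendices
\section{Proof of Lemma \ref{lem:poly}}

\begin{IEEEproof}[Proof of Lemma \ref{lem:poly}]
Integration gives $1000F(z)=650z^2+300z^3-400z^4+60z^5+\frac{50}3z^6$. Hence
\begin{equation}\label{eq:lhs}
1000\big(F(z)-a\bar f(z)\big)=12z^2-48z^3+64z^4+2z^5+\tfrac{50}{3}z^6 .
\end{equation}
Since $12-48z+64z^2=(8z-3)^2+3$, this is nonnegative for $z\ge0$. As $S(0)=0$, this settles the case $z\le\frac14$.

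Now let $z=w+\frac14$ with $0\le w\le\frac34$. The right-hand side of \eqref{eq:lhs} equals
\[
\tfrac{1573}{6144}+\tfrac{291}{256}w+\tfrac{165}{128}w^2+\tfrac{539}{24}w^3+\tfrac{657}{8}w^4+27w^5+\tfrac{50}{3}w^6 ,
\]
so that
\begin{equation}\label{eq:lhs2}
1000\big(F(z)-a\bar f(z)\big)\ge w+w^2+22w^3+82w^4+27w^5+16w^6 .
\end{equation}

To compute $S$, we use $\int_0^w\frac{y^i}{i!}\frac{(w-y)^j}{j!}\,dy=\frac{w^{i+j+1}}{(i+j+1)!}$. In the basis $y^i/i!$, the coefficients of $10f$ in degrees $1,\dots,5$ are $(13,18,-96,72,120)$. Those of $10\bar f$ in degrees $2,\dots,5$ are $(22,36,-192,120)$. Convolving the two sequences gives $100S(w)=\sum_{k=4}^{11}c_kw^k/k!$, where
\[
(c_4,\dots,c_{11})=(286,\ 864,\ -3960,\ -3768,\ 25824,\ -21024,\ -14400,\ 14400).
\]
For $0\le w\le1$, the terms of degrees $7$ and $8$ have a nonpositive sum, since $25824/8<3768$. So do the terms of degrees $9$, $10$ and $11$. Therefore
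\begin{equation}\label{eq:rhs}
1000S(w)\le120w^4+72w^5-55w^6 .
\end{equation}
Subtract \eqref{eq:rhs} from \eqref{eq:lhs2}, and use $w+w^2\ge3w^3$ on $[0,\frac34]$. This gives
\begin{align*}
1000\big(F(z)-a\bar f(z)-S(w)\big)&\ge w^3\big(25-38w-45w^2+71w^3\big)\\
&=w^3\big((3w-2)^2(8w+6)+(1+2w-3w^2-w^3)\big).
\end{align*}
The polynomial $1+2w-3w^2-w^3$ is concave on $[0,\frac34]$, and its values at the endpoints are $1$ and $\frac{25}{64}$. It is therefore positive on this interval, and the lemma follows.
\end{IEEEproof}

\end{document}
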